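\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cl}{\overline{\Gamma}}
\newcommand{\dd}{\bar d}

\begin{document}

\title[The free Ising model on hyperbolic groups]{A first-order transition for the free Ising model on hyperbolic groups, critical exponents, and Kazhdan distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a hyperbolic group whose boundary has no cut pair, such as the fundamental group of a closed hyperbolic manifold of dimension at least three. We show that the free Ising model on every Cayley graph of $\Gamma$ has a first-order transition, strictly below the critical temperature. The energy jumps, and the averaged correlations pass from exponential decay directly to uniform long-range order. No use is made of property (T). The main tool is a uniform lower bound on the Kazhdan distance of the representation of $\Gamma$ on the clusters of an insertion tolerant factor of i.i.d.\ percolation.
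\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be an infinite group with a finite symmetric generating set $S$ not containing the identity $e$, and let $G$ be the Cayley graph, with edges $\{x,xs\}$. Write $d$ for the graph metric, $|g|=d(e,g)$ and $B_k=\{g:|g|\le k\}$. For a finite $\Lambda\subset\Gamma$, the \emph{Ising model} at inverse temperature $\beta>0$ gives $\sigma\in\{\pm1\}^\Lambda$ a probability proportional to $\exp(\beta\sum\sigma_x\sigma_y)$, where the sum is over the edges inside $\Lambda$. As $\Lambda$ increases to $\Gamma$, the expectations $\langle\cdot\rangle_{\Lambda,\beta}$ converge to the \emph{free state} $\langle\cdot\rangle_\beta$. Its two-point function and (up to sign) its \emph{energy} are
\[
\tau_\beta(g)=\langle\sigma_e\sigma_g\rangle_\beta,\qquad \mathcal{U}(\beta)=\sum_{s\in S}\tau_\beta(s).
\]
Put $\beta_c=\sup\{\beta:\sum_g\tau_\beta(g)<\infty\}$, which is the usual critical point by sharpness of the phase transition \cite{ABF}. We compare the \emph{critical exponent} of the two-point function with the growth rate of the group:
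\[
\delta(\beta)=\limsup_{k\to\infty}\frac1k\log\sum_{g\in B_k}\tau_\beta(g),\qquad \delta_\Gamma=\lim_{k\to\infty}\frac1k\log\#B_k .
\]

We consider the problem of deciding when the free state depends continuously on $\beta$. It does so on amenable groups and on regular tessellations of the hyperbolic plane, and it does not on finitely presented groups with property (T); see the next section. Lattices in real hyperbolic space of dimension at least three belong to none of these classes, and to our knowledge the problem was open for them. We settle it for all the cocompact ones, as part of a more general result.

For a hyperbolic group $\Gamma$, we say that the boundary $\partial\Gamma$ \emph{has no cut pair} if it is infinite, connected, and remains connected when one or two points are removed. This holds whenever $\Gamma$ is one-ended, is not virtually a surface group, and does not split over a virtually cyclic subgroup \cite{Bowditch}.

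\begin{theorem}\label{ising}
Let $\Gamma$ be a hyperbolic group whose boundary has no cut pair, and let $G$ be any Cayley graph of $\Gamma$. There is $\beta_u\in(\beta_c,\infty)$ with the following properties.
\begin{enumerate}[(i)]
\item We have $\delta(\beta_u)<\delta_\Gamma$. Hence there are $C,c>0$ such that, for all $\beta\le\beta_u$ and all $k$,
\[
\frac1{\#B_k}\sum_{g\in B_k}\tau_\beta(g)\le Ce^{-ck}.
\]
\item We have $\inf_{\beta>\beta_u}\inf_{g\in\Gamma}\tau_\beta(g)>0$.
\item The energy is discontinuous: $\lim_{\beta\downarrow\beta_u}\mathcal{U}(\beta)>\mathcal{U}(\beta_u)$.
\end{enumerate}
\end{theorem}

A sphere of dimension at least two has no cut pair, so we obtain the following.

\begin{corollary}
The free Ising state is discontinuous in $\beta$ on every Cayley graph of the fundamental group of a closed negatively curved manifold of dimension at least three.
\end{corollary}

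For a unitary representation $\pi$ of $\Gamma$, the \emph{Kazhdan distance} to the trivial representation is
\[
\kappa_S(\pi,\one)=\inf_{\|v\|=1}\max_{s\in S}\|\pi(s)v-v\|.
\]
The function $\tau_\beta$ is a matrix coefficient of the representation of $\Gamma$ on the clusters of the random-cluster model. We show that the Kazhdan distances of these particular representations are either zero or bounded away from zero, although the group itself need not have property (T). This is Theorem \ref{gap} below, which holds for a large class of percolation processes.

\section{History and background}

On amenable transitive graphs, continuity of the free state follows from the work of Raoufi \cite{Raoufi}. On non-amenable Cayley graphs, Hutchcroft \cite{HIsing} proved that the transition at $\beta_c$ is continuous, and that the plus state is continuous at every temperature. By planar duality, the free state is then continuous on regular tessellations of the hyperbolic plane. So some hypothesis on the boundary is needed in Theorem \ref{ising}. The same paper observes that the free state is discontinuous on infinite finitely presented groups with property (T), and this is the closest earlier result. Its mechanism goes back to Lyons and Schramm \cite{LS}. It is not available for real or complex hyperbolic lattices, which have the Haagerup property.

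There is a parallel story for Bernoulli percolation at the uniqueness threshold. The infinite cluster is unique there on planar hyperbolic lattices \cite{BSplane}, and it is not unique on groups with property (T) \cite{LS} or on non-amenable products \cite{Peres}. Lalley \cite{Lalley} showed for planar tessellations that the dimension of the limit set of a cluster rises continuously to its maximal value. Hutchcroft and Pan \cite{HP} showed that it jumps on the product of a tree with $\mathbb{Z}^d$.

Theorem \ref{ising}(i) may be compared with Corlette's gap for critical exponents in quaternionic hyperbolic space \cite{Corlette}. Dougall \cite{Dougall} proved that a family of normal subgroups of a convex cocompact group has such a gap exactly when the Kazhdan distances of the quotients are bounded below. This was extended to arbitrary subgroups in \cite{CDS}, and to positive representations by Coulon, Dougall, Schapira and Tapie \cite{CDST}. We use the last of these results. The subgroups of a closed hyperbolic $3$-manifold group have no gap of this kind \cite{LiWise}, so the gap in Theorem \ref{ising} has to come from the randomness.

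We also use three ideas from probability on groups. These are Tim\'ar's mass transport for neighbouring clusters \cite{Timar}, Fr\k{a}czyk's theorem that sparse factors of i.i.d.\ are almost hyperfinite \cite{Fraczyk}, and the ``magic lemma'' of Benjamini and Schramm \cite{BSmagic}. We prove the versions of the first two that we need. The inequality $\beta_c<\beta_u$ is the Ising counterpart of a theorem of Hutchcroft for percolation \cite{HHyp}. We derive it from a Patterson--Sullivan construction.

\section{Percolation, factors of i.i.d.\ and cluster representations}

From now on $\Gamma$ and $G$ are as in Theorem \ref{ising}. In particular $\Gamma$ is non-amenable, one-ended and finitely presented. Write $E(F,F')$ for the set of edges between disjoint sets $F$ and $F'$. There is $h>0$ such that $\#E(F,\Gamma\setminus F)\ge h\#F$ for all finite $F$. Let $\nu$ be the uniform measure on $S$ and let $\rho<1$ be its spectral radius, so that $\nu^{*n}(g)\le\rho^n$. Our Hilbert spaces are real. In any unitary representation,
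\begin{equation}\label{dirichlet}
\sum_s\nu(s)\|\pi(s)v-v\|^2=2\big(\|v\|^2-\langle\pi(\nu)v,v\rangle\big).
\end{equation}

Let $(\Omega,\PP)$ be the space of families $b=(b^x)_{x\in\Gamma}$ of independent Brownian motions on $[0,1]$. The shift action of $\Gamma$ is essentially free and mixing. Its representation on functions of mean zero is contained in a multiple of the regular representation \cite{KT}. A \emph{factor of i.i.d.}\ is a measurable equivariant function of $b$. Any i.i.d.\ labelling of the vertices or edges is such a factor, so this agrees with the usual definition. We often use the \emph{mass transport principle}: if $M(x,y)\ge0$ is random with $\Gamma$-invariant law, then $\EE\sum_yM(e,y)=\EE\sum_yM(y,e)$.

Let $\omega$ be a factor of i.i.d.\ set of edges, which we call \emph{open}. Its \emph{clusters} are the components of $(\Gamma,\omega)$, and $d_\omega$ denotes distance along open paths. Put
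\[
\tau(g)=\PP(d_\omega(e,g)<\infty),\qquad\delta(\omega)=\limsup_{k\to\infty}\frac1k\log\sum_{g\in B_k}\tau(g).
\]
We call $\omega$ \emph{insertion tolerant} if there is $K<\infty$ such that $\PP(\omega\cup\{a\}\in\cdot)\le K\,\PP(\omega\in\cdot)$ for every edge $a$. In that case $\tau>0$ everywhere.

\begin{proposition}[Lyons--Schramm {\cite[Theorem 4.1]{LS}}]\label{unique}
If $\omega$ is insertion tolerant and $\inf_g\tau(g)>0$, then almost surely $\omega$ has exactly one infinite cluster.
\end{proposition}

\begin{definition}
Let $\Omega_1$ be the set of pairs $(b,C)$, where $C$ is a cluster of $\omega(b)$. Let $\Omega_2$ be the set of triples $(b,C,C')$, where $C$ and $C'$ are distinct clusters. Give each the measure obtained by integrating counting measure against $\PP$. The group $\Gamma$ preserves these measures, and we write $\pi_1,\pi_2$ for its representations on $L^2(\Omega_1),L^2(\Omega_2)$. We call $\pi_1$ the \emph{cluster representation}.
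\end{definition}

The indicator $\xi$ of $\{(b,C):e\in C\}$ is a unit vector, and
\begin{equation}\label{coefficient}
\tau(g)=\langle\pi_1(g)\xi,\xi\rangle .
\end{equation}

\section{Statement of Main Results}

Theorem \ref{ising} is deduced from the following dichotomy. Its constants do not depend on the percolation, nor on the constant $K$.

\begin{theorem}\label{gap}
Let $\Gamma$ be a hyperbolic group whose boundary has no cut pair, and let $G$ be a Cayley graph of $\Gamma$. There are $\kappa,c>0$ such that every insertion tolerant factor of i.i.d.\ percolation $\omega$ on $G$ either has a unique infinite cluster almost surely, or satisfies both
\begin{enumerate}[(i)]
\item $\kappa_S(\pi_1,\one)\ge\kappa$; and
\item $\delta(\omega)\le\delta_\Gamma-c$.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem applies to the free and wired random-cluster measures with any $q\ge1$, since these are factors of i.i.d.\ \cite{HJL}. In particular the critical exponent of a free Potts model never lies in $(\delta_\Gamma-c,\delta_\Gamma)$.
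\end{remark}

\begin{remark}
Insertion tolerance cannot be omitted. Suppose that $\Gamma$ is the fundamental group of a closed fibred hyperbolic $3$-manifold, and that $S$ contains generators of the fibre group $N$. Open exactly the edges labelled by $S\cap N$. The clusters are the cosets of $N$, and $\kappa_S(\pi_1,\one)=0$ because $\Gamma/N=\mathbb{Z}$.
\end{remark}

\section{The boundary and the random-cluster model}

We collect the facts that we need, beginning with hyperbolic geometry \cite{CDP}. Write $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$, omitting $x$ when $x=e$. Directly from the definition,
\begin{equation}\label{gromov}
(g^{-1}|x)+(g|gx)=|g|.
\end{equation}
The compact space $\cl=\Gamma\cup\partial\Gamma$ carries a metric $\dd$ such that, for some $\lambda<1$ and $C_0\ge 1$,
\begin{equation}\label{visual}
C_0^{-1}\lambda^{(x|y)}\le\dd(x,y)\le C_0\lambda^{(x|y)}\qquad(x\ne y\in\Gamma).
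\end{equation}
We write $\bar B(z,r)$ for the closed balls of $\dd$. Since $\partial\Gamma$ is connected and has no cut point, it is locally connected \cite{BM}.

\begin{proposition}[Benjamini--Schramm \cite{BSmagic}, Hutchcroft {\cite[Section 4]{HHyp}}]\label{magic}
For every $D$ there is $N$ with the following property. If $F\subset\Gamma$ is finite, then for at least half of the points $x\in F$ there are $z,z'\in\Gamma$ such that
\[
\#\{y\in F:(y|z)_x<D\text{ and }(y|z')_x<D\}\le N.
\]
\end{proposition}

In \cite{HHyp} this is stated for separated subsets of real hyperbolic space, with all but $N$ points lying in two half-spaces far from $x$. As there, one passes to $\Gamma$ by the rough similarity of Bonk and Schramm \cite{BonkSchramm}. Two points of a half-space far from $x$ have large Gromov product at $x$, which gives the form above.

We turn to the Ising model. By Griffiths' inequalities, $\langle\sigma_x\sigma_y\rangle_{\Lambda,\beta}$ increases with $\Lambda$ and with $\beta$. So $\tau_\beta(g)$ is increasing and left-continuous in $\beta$. Moreover,
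\begin{equation}\label{super}
\tau_\beta(gx)\ge\tau_\beta(g)\tau_\beta(x),\qquad\tau_\beta(g^{-1})=\tau_\beta(g)>0.
\end{equation}
The Simon--Lieb inequality \cite{Lieb} says that if $Z\subset\Lambda$ separates $x$ from $y$, and $\Lambda'$ is the union of $Z$ with the component of $x$ in $\Lambda\setminus Z$, then
\begin{equation}\label{simon}
\langle\sigma_x\sigma_y\rangle_{\Lambda,\beta}\le\sum_{z\in Z}\langle\sigma_x\sigma_z\rangle_{\Lambda',\beta}\langle\sigma_z\sigma_y\rangle_{\Lambda,\beta}.
\end{equation}

Let $\phi_\beta$ be the free random-cluster measure with $q=2$ and $p=1-e^{-2\beta}$. Let $\theta(\beta)$ be the $\phi_\beta$-probability that the cluster of $e$ is infinite.

\begin{proposition}\label{FK}\leavevmode
\begin{enumerate}[(a)]
\item The measure $\phi_\beta$ is the law of an insertion tolerant factor of i.i.d. It is positively associated and stochastically increasing in $\beta$, and it lies between the Bernoulli percolations with parameters $\tanh\beta$ and $p$.
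\item The probability that $e$ and $g$ lie in the same cluster is $\tau_\beta(g)$. For every finite set $A$ of edges,
\[
\phi_\beta(A\subset\omega)=p^{\#A}\Big\langle\prod_{\{x,y\}\in A}\frac{1+\sigma_x\sigma_y}2\Big\rangle_\beta .
\]
\item If $\beta>\beta_c$, then $\theta(\beta)>0$.
\end{enumerate}
\end{proposition}

For (a) and (b) see \cite{Grimmett,HJL}. Part (c) follows from Hutchcroft's theorem \cite{HSharp} that, on any transitive graph, the cluster volume of the free random-cluster measure has an exponential tail strictly below its percolation threshold.

\section{Proof of Theorem \ref{ising}}

Define
\[
\beta_u=\inf\{\beta:\inf_g\tau_\beta(g)>0\}.
\]
If the infinite cluster of $\phi_\beta$ is unique, then $\tau_\beta\ge\theta(\beta)^2$ by positive association. With Proposition \ref{unique}, this shows that uniqueness is equivalent to $\inf_g\tau_\beta(g)>0$.

Bernoulli percolation with parameter close to $1$ has a unique infinite cluster, because $\Gamma$ is one-ended and finitely presented \cite{BB}. Its connection probabilities are then bounded below. Comparison with Bernoulli percolation therefore gives $0<\beta_c\le\beta_u<\infty$.

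\subsection{The two thresholds are distinct}
Let $t_k$ be the restriction of $\tau_{\beta_c}$ to the sphere $\{|g|=k\}$. As $t_k$ is symmetric, left and right convolution by $t_k$ have the same norm on $\ell^r(\Gamma)$. We denote it by $\|t_k\|_{r\to r}$.

\begin{lemma}\label{criterion}
Let $r\in\{1,2\}$. If $\|t_k\|_{r\to r}<1$ for some $k\ge1$, then $\tau_\beta\in\ell^r(\Gamma)$ for some $\beta>\beta_c$.
\end{lemma}

\begin{proof}
Put $L_\beta f(x)=\sum_{|g|=k}\langle\sigma_e\sigma_g\rangle_{B_k,\beta}f(xg)$. The finitely many coefficients are continuous in $\beta$, and are at most $t_k(g)$ when $\beta=\beta_c$. So $\|L_\beta\|_{r\to r}<1$ for some $\beta>\beta_c$.

For a finite $\Lambda\ni e$, let $f(x)=\langle\sigma_x\sigma_e\rangle_{\Lambda,\beta}$ on $\Lambda$, and $f=0$ elsewhere. When $|x|>k$, the sphere of radius $k$ about $x$ separates $x$ from $e$. Thus \eqref{simon} and monotonicity in the domain give $f\le\one_{B_k}+L_\beta f$. Hence $\|f\|_r\le\#B_k/(1-\|L_\beta\|_{r\to r})$, and we let $\Lambda$ increase to $\Gamma$.
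\end{proof}

Taking $r=1$, we see that $\sum_g\tau_{\beta_c}(g)=\infty$. Let $m$ be a weak limit point, as $\beta\uparrow\beta_c$, of the probability measures on $\cl$ proportional to $\tau_\beta$. The normalising sums tend to infinity, so $m$ is supported on $\partial\Gamma$. By \eqref{super},
\begin{equation}\label{quasi}
m(gY)\ge\tau_{\beta_c}(g)\,m(Y)
\end{equation}
for all $g\in\Gamma$ and all Borel sets $Y$. We postpone the proof of the next claim.

\begin{claim}\label{atoms}
The measure $m$ has no atoms.
\end{claim}

\begin{lemma}\label{distinct}
We have $\|t_k\|_{2\to2}\to0$ as $k\to\infty$. Consequently $\beta_c<\beta_u$.
\end{lemma}

\begin{proof}
By the claim and compactness, $\sup_zm(\bar B(z,r))\to0$ as $r\to0$. Fix $r$ for which the supremum is at most $1/2$. By \eqref{gromov} and \eqref{visual}, there is $C_1$ such that each $g$ maps the complement of $\bar B(g^{-1},r)$ into $O_g=\bar B(g,C_1\lambda^{|g|})$. So \eqref{quasi} gives $m(O_g)\ge\tau_{\beta_c}(g)/2$.

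If $|g|=|g'|=k$ and $O_g$ meets $O_{g'}$, then $d(g,g')$ is bounded by \eqref{visual}. So these sets have bounded overlap. If $|g|=k$ and $(g|x)\ge k/2$, then $O_g\subset\bar B(x,(C_0+C_1)\lambda^{k/2})$. It follows that there are $C_2$ and $\epsilon_k\to0$ with
\[
\sum_gt_k(g)\le C_2,\qquad\sup_{x\in\Gamma}\sum_{g:\,(g|x)\ge k/2}t_k(g)\le\epsilon_k .
\]

The matrix of left convolution has entry $t_k(g)$ at $(x,y)$, where $y=gx$. Split it into the part where $(g^{-1}|x)\ge k/2$ and the rest. On the rest we have $(g|y)>k/2$, by \eqref{gromov}. The first part has row sums at most $\epsilon_k$ and column sums at most $C_2$, and for the second part the roles are exchanged. Schur's test gives $\|t_k\|_{2\to2}\le2\sqrt{C_2\epsilon_k}$.

By Lemma \ref{criterion}, $\tau_\beta\in\ell^2(\Gamma)$ for some $\beta>\beta_c$, and then $\beta\le\beta_u$.
\end{proof}

\begin{proof}[Proof of Claim \ref{atoms}]
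Suppose that $\zeta$ is an atom. By \eqref{quasi}, so is every point of $\Gamma\zeta$. We find $\zeta_1,\zeta_2\in\Gamma\zeta$ and indices $i(g)\in\{1,2\}$ such that the fibres of $g\mapsto g\zeta_{i(g)}$ have bounded size. Since $\tau_{\beta_c}(g)\le m(\{g\zeta_i\})/m(\{\zeta_i\})$, this makes $\tau_{\beta_c}$ summable, which is a contradiction.

If the stabiliser of $\zeta$ is finite, take $\zeta_1=\zeta_2=\zeta$. Otherwise the stabiliser of each $\eta\in\Gamma\zeta$ is virtually cyclic and fixes exactly one other boundary point $\eta^*$, and $(g\eta)^*=g\eta^*$. As $\Gamma$ is non-elementary, we may choose $\zeta_1,\zeta_2$ so that the pairs $\{\zeta_i,\zeta_i^*\}$ are disjoint. Let $i=i(g)$ index a pair furthest from $g^{-1}$.

The points $g^{-1},\zeta_i,\zeta_i^*$ are then uniformly separated for $\dd$. So $e$ lies within a bounded distance of all three sides of a geodesic triangle with these vertices. Thus $g$ lies within a bounded distance of all three sides of a triangle with vertices $e,\eta,\eta^*$, where $\eta=g\zeta_i$. For a given $\eta$, such points $g$ form a set of bounded diameter.
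\end{proof}

\subsection{The jump}

\begin{proof}[Proof of Theorem \ref{ising}]
Let $\tilde\nu$ be the average of $\nu$ and the point mass at $e$. For $\beta<\beta_u$ there is no unique infinite cluster, so Theorem \ref{gap}(i) applies to $\phi_\beta$. By \eqref{dirichlet}, $0\le\pi_1(\tilde\nu)\le1-\kappa^2/(4\#S)$ as a self-adjoint operator. Hence \eqref{coefficient} gives
\[
\sum_g\tilde\nu^{*n}(g)\tau_\beta(g)\le\Big(1-\frac{\kappa^2}{4\#S}\Big)^n
\]
for all $n$. The bound does not depend on $\beta$, so by left-continuity it holds at $\beta_u$. Thus
\begin{equation}\label{noorder}
\inf_g\tau_{\beta_u}(g)=0,
\end{equation}
and Theorem \ref{gap}(ii) gives $\delta(\beta_u)<\delta_\Gamma$. Since $\#B_k\ge e^{k\delta_\Gamma}$ and $\tau_\beta$ increases with $\beta$, part (i) follows.

For $\beta>\beta_u$ the infinite cluster is unique, so $\tau_\beta\ge\theta(\beta)^2\ge\theta(\beta_u)^2$. The last quantity is positive, by Lemma \ref{distinct} and Proposition \ref{FK}(c). This proves (ii).

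Suppose that (iii) fails. Then $\tau_\beta(s)\to\tau_{\beta_u}(s)$ as $\beta\downarrow\beta_u$, for each $s\in S$. By Proposition \ref{FK}(b), the one-edge marginals of $\phi_\beta$ converge to those of $\phi_{\beta_u}$. These measures are stochastically ordered, so all cylinder probabilities converge.

Now $\sigma_e\sigma_g$ is the product of $\sigma_x\sigma_y$ along a path from $e$ to $g$. It is therefore a linear combination of the products in Proposition \ref{FK}(b). Hence $\tau_\beta(g)\to\tau_{\beta_u}(g)$ for every $g$, and (ii) contradicts \eqref{noorder}.
\end{proof}

\section{Auxiliary lemmas}

We prove three independent statements, which are Lemmas \ref{pairs}, \ref{sparse} and \ref{wall}. The first will turn an almost invariant vector into a partition of $\Gamma$ with a sparse boundary. The second says that a sparse factor of i.i.d.\ set contains finite pieces that are nearly isolated. The third says that the boundary of a locally optimal partition contains no such pieces.

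\subsection{Pairs of clusters}
The mass transport in the next proof is adapted from \cite{Timar}.

\begin{lemma}\label{pairs}
If $\omega$ is insertion tolerant, then $\langle\pi_2(\nu)w,w\rangle\le\rho\|w\|^2$ for all $w\in L^2(\Omega_2)$.
\end{lemma}

\begin{proof}
For $R,L\in\mathbb{N}$, let $Z\subset\Omega_2$ consist of the triples $(b,C,C')$ such that both clusters meet $B_R$, and $C\cap B_{R+1}$ has $d_\omega$-diameter at most $L$. This set has finite measure, and it exhausts $\Omega_2$ if we let $L\to\infty$ and then $R\to\infty$. So we may assume that $0\le w\le\one_Z$ and $w\ne0$.

Let $Q=\one_Z\pi_2(\nu)\one_Z$. It is self-adjoint and preserves non-negative functions. For even $n$, Jensen's inequality gives
\[
\big(\langle Qw,w\rangle/\|w\|^2\big)^n\le\langle Q^nw,w\rangle/\|w\|^2\le\langle Q^n\one_Z,\one_Z\rangle/\|w\|^2 .
\]
It is therefore enough to show that $\langle Q^n\one_Z,\one_Z\rangle=O(n\rho^n)$.

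Fix $z=(b,C,C')\in Z$. Choose a simple path $\gamma$ in $B_R$ that starts at a vertex $\gamma_0\in C$, ends in $C'$, and has no other vertex in $C\cup C'$. Note that $b$ and $\gamma$ determine $z$.

The value $Q^n\one_Z(z)$ is the probability that a simple random walk $e=x_0,\dots,x_n$ satisfies $x_i^{-1}z\in Z$ for all $i$. On this event, the ball $x_nB_R$ contains some $u\in C$ and $u'\in C'$ with $d_\omega(\gamma_0,u)\le nL$. In $\omega\cup\gamma$ the vertices $u$ and $u'$ are connected, and every open path between them visits $\gamma_0$.

Let $N(\omega,a)$ count the pairs $(u,u')$ in a common cluster of $\omega$ such that $d(u,u')\le2R$, $d_\omega(a,u)\le nL$, and every open path from $u$ to $u'$ visits $a$. We have shown that
\[
Q^n\one_Z(z)\le\rho^n\,\#B_R\;N(\omega\cup\gamma,\gamma_0).
\]
A pair $(u,u')$ is counted only by vertices $a$ among the first $nL+1$ on a shortest open path from $u$ to $u'$. By mass transport, $\EE N(\omega,a)\le(nL+1)\#B_{2R}$. Summing over the finitely many possible $\gamma$, and using insertion tolerance, we obtain
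\[
\langle Q^n\one_Z,\one_Z\rangle\le\rho^n(nL+1)\,\#B_R\,\#B_{2R}\sum_\gamma K^{\mathrm{length}(\gamma)}.\qedhere
\]
\end{proof}

\subsection{Sparse factors of i.i.d.}
Call a set $W\subset\Gamma$ \emph{$R$-expanding} if, for every finite $F\subset W$, at least half of the points of $F$ lie within distance $R$ of $W\setminus F$. The next lemma is a form of Fr\k{a}czyk's theorem \cite{Fraczyk}. Our proof uses the F\"ollmer drift \cite{Follmer} in place of his entropy support maps.

\begin{lemma}\label{sparse}
For every $R$ there is $\epsilon_0>0$ such that no factor of i.i.d.\ set $W\subset\Gamma$ with $0<\PP(e\in W)<\epsilon_0$ is almost surely $R$-expanding.
\end{lemma}

\begin{proof}
For an event $A\subset\Omega$ of positive probability, let $M_t$ be its conditional probability given the Brownian motions up to time $t$. By martingale representation, $dM_t=\sum_yH_t^y\,db_t^y$ for a unique square-integrable predictable $H$ with values in $\ell^2(\Gamma)$. Put $u^A=H/M$ while $M>0$. On $A$ the martingale stays positive, so there $u^A$ is an element of $L^2([0,1];\ell^2(\Gamma))$. We write $\|\cdot\|$ for the norm of this space, and we need two estimates.

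Put $T=-\log\PP(A)$. On $A$, It\^o's formula for $\log M$ gives $T=\int u^A\cdot db-\frac12\|u^A\|^2$. Stop when $M$ reaches $1/j$, apply the exponential martingale inequality, and let $j\to\infty$. This gives, for all $L>0$,
\begin{equation}\label{large}
\PP(A\cap\{\|u^A\|\le L\})\le e^{-T^2/(2L^2)}.
\end{equation}

Next let $A'\subset A$ have positive probability, with martingale $M'\le M$. By It\^o's formula, the non-positive process $M'\log(M'/M)$ has drift $\frac12M'|u^{A'}-u^A|^2$. Stop when $M'$ reaches $1/j$, take expectations, and let $j\to\infty$. This gives
\begin{equation}\label{close}
\EE\big[\one_{A'}\|u^{A'}-u^A\|^2\big]\le2\PP(A')\log\frac{\PP(A)}{\PP(A')}\le\PP(A).
\end{equation}

Now let $A_x=\{x\in W\}$, $\epsilon=\PP(A_e)$ and $u_x=u^{A_x}$. The family $(u_x)$ is equivariant, by uniqueness of $H$. By \eqref{large}, $u_x\ne0$ almost surely on $A_x$. Applying \eqref{close} twice with $A'=A_e\cap A_x$, and then the Cauchy--Schwarz inequality, we get
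\[
\EE\big[\one_{A_e\cap A_x}\|u_e-u_x\|\big]\le2\epsilon .
\]
For $x\in W$ define a probability measure on $\Gamma$ by $q_x(y)=\|u_x\|^{-2}\int_0^1(u_x^y)^2\,dt$. When $e,x\in W$, we have $\|q_e-q_x\|_1\le4\|u_e-u_x\|/\|u_e\|$.

Take i.i.d.\ exponential variables $(X_y)_{y\in\Gamma}$, independent of $b$. For $x\in W$, let $\psi(x)$ be the vertex $y$ minimising $X_y/q_x(y)$. Given $b$, the probability that $\psi(e)=\psi(x)=y$ is at least $\min(q_e(y),q_x(y))/\sum_{y'}\max(q_e(y'),q_x(y'))$. So $\psi(e)\ne\psi(x)$ with conditional probability at most $\|q_e-q_x\|_1$.

Call $x\in W$ \emph{exposed} if $\psi$ is not constant on $W\cap xB_R$. The estimates above, with $T=-\log\epsilon$, give
\[
\PP(e\text{ is exposed}\mid e\in W)\le e^{T-T^2/(2L^2)}+\frac{8\,\#B_R}{L}.
\]
Take $L=32\,\#B_R$. If $\epsilon$ is small enough in terms of $R$, the right side is less than $1/2$.

By mass transport, the fibres of $\psi$ are finite. By mass transport again, the left side is the expected proportion of exposed points in the fibre containing $e$, given that $e\in W$. If $W$ were $R$-expanding, this proportion would be at least $1/2$.
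\end{proof}

\subsection{Stable partitions}
This subsection is deterministic.

\begin{definition}
A set $U\subset\Gamma$ is \emph{thick} if $\#E(F,U\setminus F)\ge\frac h4\#F$ for all finite $F\subset U$. A partition of $\Gamma$ is \emph{stable} if the complement of each class is thick. The \emph{wall} of a partition is the set of vertices that have a neighbour in another class.
\end{definition}

We regard partitions as equivalence relations, with the topology of pointwise convergence. The stable partitions form a compact $\Gamma$-invariant set.

\begin{lemma}\label{bound}
For each $r>0$ there is $M(r)$ with the following property. If $U$ is thick, $Y\subset\Gamma$, and only finitely many $x\in U$ satisfy $\dd(x,Y)<r$, then $\#(U\cap Y)\le M(r)$.
\end{lemma}

\begin{proof}
Choose $q>1$ with $\sum_x\lambda^{q|x|}<\infty$, and put $\alpha=1-1/q$. For $0<t\le r$ let $U_t=\{x\in U:\dd(x,Y)<t\}$ and $n(t)=\#U_t$. By \eqref{visual}, an edge at $x$ belongs to $E(U_t,U\setminus U_t)$ for a set of $t$ of length at most $C_0\lambda^{|x|-1}$. Integrate the thickness inequality over $[a,a']\subset(0,r]$ and use H\"older's inequality:
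\[
\frac h4(a'-a)\,n(a)\le C_0\,\#S\sum_{x\in U_{a'}}\lambda^{|x|-1}\le C\,n(a')^\alpha,
\]
where $C$ depends only on $G$. With $r_j=(1-2^{-j})r$ this reads
\[
n(r_j)\le\frac{2^{j+3}C}{hr}\,n(r_{j+1})^\alpha .
\]
The numbers $n(r_j)$ are bounded by $n(r)<\infty$. Iterating, we find
\[
\#(U\cap Y)\le n(r_1)\le\prod_{j\ge1}\Big(\frac{2^{j+3}C}{hr}\Big)^{\alpha^{j-1}}<\infty.\qedhere
\]
\end{proof}

\begin{lemma}\label{empty}
A thick set $U$ with at most two accumulation points in $\partial\Gamma$ is empty.
\end{lemma}

\begin{proof}
Let $\gamma:\mathbb{Z}\to\Gamma$ be a geodesic whose endpoints include the accumulation points of $U$. For $x\in\Gamma$, choose $P(x)\in\mathbb{Z}$ so that $\gamma(P(x))$ is a nearest point of $\gamma$ to $x$. By hyperbolicity there is an integer $c_0$ such that $|P(x)-P(y)|\le c_0$ for adjacent $x,y$, and $(x|\gamma(j))_{\gamma(P(x))}\le c_0$ for all $x$ and $j$.

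So the set $\gamma(k)^{-1}P^{-1}(k)$ is at $\dd$-distance at least $2r:=C_0^{-1}\lambda^{c_0}$ from the endpoints of $\gamma(k)^{-1}\gamma$. Its $r$-neighbourhood therefore contains only finitely many points of $\gamma(k)^{-1}U$. Lemma \ref{bound} gives $\#(U\cap P^{-1}(k))\le M(r)$ for all $k$.

The finite set $U\cap P^{-1}[-n,n]$ is then joined to the rest of $U$ by at most $2c_0M(r)\#S$ edges. By thickness its size is bounded independently of $n$, so $U$ is finite. Taking $F=U$ in the definition of thickness shows that $U$ is empty.
\end{proof}

The next lemma is where the absence of cut pairs is used.

\begin{lemma}\label{three}
There is $r_0>0$ such that, if $W$ is the wall of a stable partition and $e\in W$, then $W\setminus(\bar B(z,r_0)\cup\bar B(z',r_0))$ is infinite for all $z,z'\in\cl$.
\end{lemma}

\begin{proof}
Suppose not. Then there are stable partitions $\mathcal{P}_n$ with walls $W_n\ni e$, and points $z_n,z_n'$, such that all but finitely many points of $W_n$ lie in $\bar B(z_n,1/n)\cup\bar B(z_n',1/n)$. Pass to a subsequence along which $\mathcal{P}_n\to\mathcal{P}$, $z_n\to z$ and $z'_n\to z'$. The partition $\mathcal{P}$ is stable and its wall contains $e$.

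Every vertex $w$ on a geodesic from $x$ to $y$ satisfies $(x|w)\ge(x|y)$. So geodesics between vertices near a point $\zeta\in\partial\Gamma$ stay near $\zeta$. If $\zeta$ is not in the closure of $W_n$, then all vertices sufficiently near $\zeta$ lie in one class of $\mathcal{P}_n$. This class is a locally constant function of $\zeta$.

Fix $r>0$ small enough that $Y_r=\{x\in\Gamma:\dd(x,\{z,z'\})\ge2r\}$ is infinite. The space $\partial\Gamma\setminus\{z,z'\}$ is connected, locally connected and locally compact. It therefore has a compact connected subset $J$ containing every $\zeta\in\partial\Gamma$ with $\dd(\zeta,\{z,z'\})\ge r$.

For large $n$, the set $J$ misses the closure of $W_n$. So a single class $C_n$ of $\mathcal{P}_n$ contains all vertices near $J$. The thick set $\Gamma\setminus C_n$ then has only finitely many points in the $r$-neighbourhood of $Y_r$. By Lemma \ref{bound}, $\#(Y_r\setminus C_n)\le M(r)$.

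Fix $2M(r)+1$ points of $Y_r$, taking $M(r)$ to be an integer. The class $C_n$ is the one containing the majority of them. Passing to the limit, one class $C$ of $\mathcal{P}$ contains all but $M(r)$ points of $Y_r$. The sets $Y_r$ are nested and infinite, so $C$ does not depend on $r$. Thus the thick set $\Gamma\setminus C$ can accumulate only at $z$ and $z'$. By Lemma \ref{empty} it is empty, although the wall of $\mathcal{P}$ contains $e$.
\end{proof}

\begin{lemma}\label{wall}
There is $R$ such that the wall of every stable partition is $R$-expanding.
\end{lemma}

\begin{proof}
Choose $D$ with $C_0\lambda^D<r_0$, and let $N$ be given by Proposition \ref{magic}. By Lemma \ref{three} and compactness, there is $R$ with the following property. Whenever the wall $W$ of a stable partition contains $e$, and $z,z'\in\cl$, more than $N$ points of $W\cap B_R$ lie outside $\bar B(z,r_0)\cup\bar B(z',r_0)$.

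Translating, for every $x\in W$ and $z,z'\in\Gamma$ there are more than $N$ points $y\in W\cap xB_R$ with $(y|z)_x<D$ and $(y|z')_x<D$. Let $F\subset W$ be finite, and let $x,z,z'$ be as in Proposition \ref{magic}. One of these points $y$ must then lie outside $F$. This applies to at least half of the points $x\in F$.
\end{proof}

\section{Proof of Theorem \ref{gap}(i)}

Fix $R$ as in Lemma \ref{wall}, and then $\epsilon_0$ as in Lemma \ref{sparse}. Both depend only on $G$.

A \emph{labelling} $f$ assigns to each vertex $x$ a cluster $f(x)$ of $\omega$, as a measurable equivariant function of $b$. The cluster $f(x)$ need not contain $x$. Put
\[
\mathcal{E}(f)=\sum_{s\in S}\PP(f(e)\ne f(s)).
\]

\begin{lemma}\label{constant}
If some labelling $f_0$ has $\mathcal{E}(f_0)<\epsilon_0$, then some labelling is almost surely constant on $\Gamma$.
\end{lemma}

\begin{proof}
Labellings, up to null sets, form a complete metric space under $\Delta(f,f')=\PP(f(e)\ne f'(e))$, and $\mathcal{E}$ is continuous. By Ekeland's variational principle \cite{Ekeland}, there is $f$ with $\mathcal{E}(f)\le\mathcal{E}(f_0)$ and
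\begin{equation}\label{ekeland}
\mathcal{E}(f')\ge\mathcal{E}(f)-\tfrac h2\Delta(f,f')\qquad\text{for all }f'.
\end{equation}

We show that the partition of $\Gamma$ into level sets of $f$ is almost surely stable. Otherwise there are a vertex $z$, a non-empty finite set $F$ and an event $A$ of positive probability on which $U=\{x:f(x)\ne f(z)\}$ satisfies
\[
F\subset U,\qquad\#E(F,U\setminus F)<\tfrac h4\#F .
\]
On $A$, consider giving every vertex of $F$ the label $f(z)$. This lowers the number of edges with differently labelled ends by at least
\[
\#E(F,\Gamma\setminus F)-2\,\#E(F,U\setminus F)\ge\tfrac h2\#F .
\]

The action on $\Omega$ is essentially free. So there is $A'\subset A$ of positive probability such that, for each $b$, the sets $gF$ with $g^{-1}b\in A'$ are at mutual distance at least $2$. Define $f'$ by giving each such $gF$ the label $f(gz)$, and leaving the other labels unchanged. Each edge is counted by $\mathcal{E}$ at both of its ends, so mass transport gives
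\[
\Delta(f,f')=\#F\,\PP(A'),\qquad\mathcal{E}(f')\le\mathcal{E}(f)-h\,\#F\,\PP(A').
\]
This contradicts \eqref{ekeland}.

By Lemma \ref{wall}, the wall $W$ of the partition is almost surely $R$-expanding. It is a factor of i.i.d.\ with $\PP(e\in W)\le\mathcal{E}(f)<\epsilon_0$. By Lemma \ref{sparse} it is almost surely empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}(i)]
Suppose that a unit vector $v\in L^2(\Omega_1)$ satisfies $\|\pi_1(s)v-v\|\le\kappa$ for all $s\in S$. We show that, if $\kappa$ is small enough in terms of $G$, then $\omega$ has a unique infinite cluster. Replacing $v$ by $|v|$, we may assume that $v\ge0$.

For $x\in\Gamma$, let $v_x$ be the random $\ell^2$ function $C\mapsto(\pi_1(x)v)(b,C)$ on the set of clusters, and put $a=\|v_e\|_2$. Then $\EE a^2=1$ and $\EE\|v_s-v_e\|_2^2\le\kappa^2$. In particular each $s\in S$ moves $a\in L^2(\Omega)$ by at most $\kappa$. By \eqref{dirichlet},
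\[
\mathrm{Var}(a)\le\frac{\kappa^2}{2(1-\rho)}.
\]

Define $w\in L^2(\Omega_2)$ by $w(b,C,C')=v_e(C)v_e(C')/a$, with $w=0$ when $a=0$. The map $u\mapsto u\otimes u/\|u\|$ is $3$-Lipschitz on any Hilbert space, so $\|\pi_2(s)w-w\|\le3\kappa$. By Lemma \ref{pairs} and \eqref{dirichlet},
\[
\EE\Big[a^2-\max_Cv_e(C)^2\Big]\le\EE\Big[a^2-a^{-2}\sum_Cv_e(C)^4\Big]=\|w\|^2\le\frac{9\kappa^2}{2(1-\rho)}.
\]

Hence, outside an event of probability $O(\kappa^2)$, the function $v_e$ has one entry greater than $3/4$, its other entries are less than $1/4$, and $\|v_s-v_e\|_2<1/4$ for all $s\in S$. The implied constant depends only on $G$. Let $f_0(x)$ be the cluster $C$ with $v_x(C)>1/2$ if there is exactly one such cluster, and the cluster of $x$ otherwise. Then $\mathcal{E}(f_0)=O(\kappa^2)$. We fix $\kappa$ so that this is less than $\epsilon_0$.

Lemma \ref{constant} now provides an equivariantly chosen cluster $C_*$. By invariance $\PP(e\in C_*)>0$, and by mixing
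\[
\liminf_{|g|\to\infty}\tau(g)\ge\PP(e\in C_*)^2>0 .
\]
Since $\tau$ is everywhere positive, Proposition \ref{unique} shows that the infinite cluster is unique.
\end{proof}

\section{Proof of Theorem \ref{gap}(ii)}

Let $\pi$ be the representation of $\Gamma$ on $L^2$ of a $\sigma$-finite measure preserving action. Let $\delta_\pi$ be the infimum of those $t$ for which the finite partial sums of $\sum_ge^{-t|g|}\pi(g)$ are uniformly bounded in norm. The following is a special case of a theorem on positive unitary representations and strongly positively recurrent actions. The cocompact action of $\Gamma$ on $G$ is such an action.

\begin{proposition}[Coulon--Dougall--Schapira--Tapie \cite{CDST}]\label{twisted}
For every $\kappa>0$ there is $c>0$, depending only on $G$ and $\kappa$, such that $\kappa_S(\pi,\one)\ge\kappa$ implies $\delta_\pi\le\delta_\Gamma-c$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{gap}(ii)]
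Suppose that $\omega$ does not have a unique infinite cluster. By part (i), Proposition \ref{twisted} applies to $\pi_1$, and we may take $c<\delta_\Gamma$. For $t>\delta_\Gamma-c$, equation \eqref{coefficient} gives
\[
e^{-tk}\sum_{g\in B_k}\tau(g)\le\Big\langle\sum_{g\in B_k}e^{-t|g|}\pi_1(g)\xi,\xi\Big\rangle ,
\]
and the right side is bounded in $k$. Thus $\delta(\omega)\le\delta_\Gamma-c$.
\end{proof}

\end{document}
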